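\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Aff}{\mathbf A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\bmu}{\boldsymbol\mu}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frob}{Frob}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
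\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Prime values of prehomogeneous invariants]{Prime values of invariants of prehomogeneous vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kotsovolis and Woo proved the Bateman--Horn conjecture for the determinant, the Pfaffian and the determinant of a symmetric matrix. We prove it, together with Chowla's conjecture, for every integral form whose non-zero level sets are simply connected orbits of a semisimple linear group, provided that the stabilizer projects non-trivially to each simple factor. This covers all integral models of the invariants of $23$ of the $29$ types of irreducible reduced regular prehomogeneous vector spaces. The stabilizer is allowed to be a torus. In particular, we obtain prime number theorems for Cayley's hyperdeterminant and for the resultant of two quadratic polynomials, which are quartic forms in eight and six variables.
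\end{abstract}

\maketitle

\section{Introduction}

A central problem of analytic number theory is to count the prime values of a polynomial. Let $P\in\ZZ[x_1,\dots,x_N]$ be an absolutely irreducible form of degree $d\ge2$, and put
\[
\beta(p)=p^{-N}\#\{x\in\FF_p^N \mid P(x)=0\},\qquad C_P=\prod_p\frac{1-\beta(p)}{1-p^{-1}}.
\]
Let $\Omega\subset\RR^N$ be a bounded Jordan measurable set, and let $\Omega_+$ be the part of $\Omega$ where $P>0$. The Bateman--Horn conjecture in several variables (cf. \cite{BH}, \cite[Appendix A]{DS}) predicts that
\begin{equation}\label{eq.BH}
\#\{x\in\ZZ^N\cap T\Omega \mid P(x)\text{ is prime}\}=\bigl(C_P\vol(\Omega_+)+o(1)\bigr)\frac{T^N}{d\log T}
\end{equation}
as $T\to\infty$. Let $\lambda$ be the Liouville function, with $\lambda(-m)=\lambda(m)$ and $\lambda(0)=0$. Chowla's conjecture for $P$ predicts that
\begin{equation}\label{eq.Chowla}
\sum_{x\in\ZZ^N\cap T\Omega}\lambda(P(x))=o(T^N).
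\end{equation}

For $d\ge3$, formulas like (\ref{eq.BH}) are known only for special classes of forms. Heath-Brown \cite{HB} and Maynard \cite{May} treated incomplete norm forms. Destagnol and Sofos \cite{DS} used the circle method for forms whose singular locus has codimension greater than $2^{d-1}(d-1)$; for a quartic this needs at least $25$ variables. A third class consists of forms with a large symmetry group. Friedlander and Iwaniec \cite{FI} counted the prime values of $x_1^2+x_2^2+x_3^2$ by means of Gauss's class number formula. Kotsovolis and Woo \cite{KW} proved (\ref{eq.BH}), with $\Omega$ a cube, for the determinant, the Pfaffian and the determinant of a symmetric matrix. Their work is the closest to ours. It combines the equidistribution of the integer points on each level set (Linnik's problem, cf. \cite{Oh}, \cite{EO}) with an upper bound sieve and, for symmetric matrices, with Siegel's mass formula.

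We say that $P$ satisfies \emph{condition} (H) if there is a connected, simply connected, semisimple group $G$ over $\CC$, acting linearly on $\CC^N$ with finite kernel and preserving $P$, such that
\begin{itemize}
\item[(H1)] $G$ is transitive on the hypersurface $P=1$;
\item[(H2)] the stabilizer $H$ of a point of this hypersurface is connected;
\item[(H3)] $H$ has non-trivial image in every simple factor of $G$.
\end{itemize}
Given (H1), condition (H2) says that the hypersurface is simply connected. Condition (H) concerns only $P$ over $\CC$. Nothing is assumed about its integral, rational or real structure, and $H$ need be neither semisimple nor maximal. Our main result is the following.

\begin{theorem}\label{th.main}
If $P$ satisfies {\rm (H)}, then {\rm (\ref{eq.BH})} and {\rm (\ref{eq.Chowla})} hold for every bounded Jordan measurable set $\Omega$.
\end{theorem}

Sato and Kimura \cite[\S7]{SK} divided the irreducible reduced regular prehomogeneous vector spaces into $29$ types, some of which are infinite families.

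\begin{corollary}\label{cor.SK}
Suppose that over $\CC$ the form $P$ is the irreducible relative invariant of such a space, of type other than $(4)$, $(8)$, $(9)$, $(11)$, $(12)$ and $(28)$. Then {\rm (\ref{eq.BH})} and {\rm (\ref{eq.Chowla})} hold.
\end{corollary}

The three families of \cite{KW} are the types $(1)$, $(2)$ and $(3)$. The others include Gram determinants, the invariants of degrees $4$, $7$ and $16$ of trivectors in $6$, $7$ and $8$ variables, the octic invariant of $\mathrm{Spin}_{14}$, and the quartic invariant of $E_7$. We do not settle the six excluded types. Their invariants are discriminants of cubic, quartic or quintic rings, and (H2) fails for them.

Here are two examples in few variables, in both of which $H$ is a torus. For $2\times2$ matrices $A$ and $B$, Cayley's hyperdeterminant $\Det(A,B)$ is the discriminant of the binary quadratic form $\det(sA+tB)$. For binary quadratic forms $f_1$ and $f_2$, let $\Res(f_1,f_2)$ be their resultant.

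\begin{corollary}\label{cor.explicit}
As $T\to\infty$,
\begin{align*}
\#\{x\in\ZZ^8\cap[-T,T]^8 \mid |\Det(x)|\text{ is prime}\}&\sim\frac{1}{\zeta(4)}\,\frac{(2T)^8}{4\log T},\\
\#\{x\in\ZZ^6\cap[-T,T]^6 \mid |\Res(x)|\text{ is prime}\}&\sim\frac{1}{\zeta(2)}\,\frac{(2T)^6}{4\log T}.
\end{align*}
\end{corollary}

The proof uses no equidistribution theorem for individual level sets and no case by case computation of local densities. We compare the number of points on $P=m$ with its average over $G(\QQ)\backslash G(\AAA)$, which we call the mass. The mass formula bounds this average by an Euler product. On the other hand, by an upper bound sieve, the points whose value lies in \emph{any} given set of integers without small prime factors have absolutely continuous limit measures. Ergodicity then shows that the number of points is at most the mass for almost all such $m$. Finally, the fundamental lemma of the sieve evaluates the total number of points, and this forces the inequality to be an equality for almost all $m$, in particular for almost all primes. The argument gives no rate of convergence.

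The mass formula that we need is due to Borovoi and Rudnick \cite{BR}, and its expression by Brauer classes to Wei and Xu \cite{WX}. We handle local densities as volumes of unions of orbits in $\ZZ_p^N$, as Katsurada, Kim and Yamauchi \cite[\S\S3, 6]{KKY} do for the exceptional Jordan algebra. The use of an auxiliary split prime goes back to Linnik, and a sieve is used to obtain absolute continuity of limit measures in the work of Sarnak and Ubis \cite{SU}.

The plan is as follows. In Section 2, we show that $G$ can be taken over $\QQ$, and we verify (H) for the forms in the two corollaries. In Section 3, we study the local densities. In Section 4, we give the mass formula and show that the non-trivial Brauer classes contribute little to it. In Section 5, we approximate the singular series by a short product. Section 6 contains the sieve estimates, and Section 7 the ergodic argument. In Section 8, we prove a Hardy--Littlewood formula for almost all integers and almost all primes (Theorem \ref{th.HL}), and deduce Theorem \ref{th.main} from it.

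\smallskip

\noindent{\bf Notation.} The letters $p$ and $\ell$ denote primes, $\AAA$ is the adele ring of $\QQ$, and $\Aff^N$ is affine space. We put ${\bf e}(t)=\exp(2\pi\sqrt{-1}\,t)$. Haar measures are normalized by $\vol(\ZZ_p)=1$. We write $X_t$ for the hypersurface $P=t$, and put $D=X_0$ and $U=\Aff^N\setminus D$. For $t\ne0$, let $\omega_t$ be the gauge form $dx_1\cdots dx_N/dP$ on $X_t$. A box is a product of $N$ bounded intervals. Implied constants may depend on $P$, on the test function $\varphi$ of Section 4, and on $\varepsilon$ when it occurs. Unless indicated, they do not depend on $p$, $m$, $T$ or on the parameters $w$ and $\delta$ introduced below. The symbol $o(1)$ refers to $T\to\infty$ with $w$ and $\delta$ fixed.

\section{Forms satisfying condition (H)}

\begin{lemma}\label{lem.rational}
Suppose that $P$ satisfies {\rm (H)}. Then $P$ is absolutely irreducible, $H$ is reductive, and the group $G$ and its action can be chosen to be defined over $\QQ$.
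\end{lemma}

\begin{proof}
Since $G$ is connected and has no characters, it fixes each irreducible factor $Q$ of $P$. Thus $Q$ is constant on $X_1$, and by homogeneity $Q^d$ is a constant multiple of $P^{\deg Q}$. Hence $P=cQ^k$, and $k=1$ because $X_1$ is connected. As $X_1=G/H$ is affine, $H$ is reductive by Matsushima's theorem.

Let $A$ be the identity component of the stabilizer of $P$ in $GL_N$. It is defined over $\QQ$. Let $G'$ be the simply connected cover of the derived group of a Levi $\QQ$-subgroup of $A$. By the conjugacy theorem for Levi subgroups, after conjugating by an element of $A(\CC)$ we have a homomorphism $G\to G'_\CC$ compatible with the actions. So $G'$ satisfies (H1), and it satisfies (H2) because $X_1(\CC)$ is simply connected. Suppose that the stabilizer $H'$ in $G'$ has trivial image in a simple factor $G_1'$. Then there is an equivariant surjection $X_1=G'/H'\to G_1'$, so the homomorphism $G\to G_1'$ is surjective and kills $H$. Such a homomorphism is the projection to a simple factor of $G$ followed by an isomorphism. This contradicts (H3).
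\end{proof}

\begin{proposition}\label{prop.SK}
The forms in Corollary \ref{cor.SK} satisfy {\rm (H)}.
\end{proposition}

\begin{proof}
We work over $\CC$ and use the tables in \cite[\S7]{SK} and \cite[Appendix]{Ki}. The invariants of the types $(16)$--$(19)$, $(25)$ and $(26)$ also occur in type $(15)$, so we may omit these types. In type $(1)$ we have $P=\det$, and $G=SL_n\times SL_n$ satisfies (H). In the other cases, let $G$ be the simply connected cover of the derived group of the given group. The set $U$ is a single orbit of $G$ and the scalars. Hence $X_1$ is a finite union of $G$-orbits of the same dimension. It is connected because $P$ is irreducible, and (H1) follows.

For the types in question, the $b$-function of $P$ has no root greater than $-1$, by \cite[Appendix]{Ki}. So the pair $(\Aff^N,D)$ is log canonical by \cite[Theorem 10.6]{Kol}. By Bertini's theorem, a general plane section of the projective hypersurface $P=0$ is a log canonical plane curve, that is, a curve with at most nodes. By Zariski's hyperplane theorem and the theorem of Deligne and Fulton \cite{De}, the complement of $P=0$ in $\mathbf P^{N-1}(\CC)$ has abelian fundamental group. This group is then cyclic of order $d$. As $X_1(\CC)$ is a connected cover of this complement of degree $d$, it is simply connected. This gives (H2).

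In all these types $H$ has positive dimension, which gives (H3) when $G$ is simple. The remaining cases are as follows.
\[
\begin{array}{c|c|c|c}
\text{type}&G&\mathrm{Lie}(H)&\text{image in the last factor}\\ \hline
(10)&SL_5\times SL_3&\mathfrak{sl}_2&\mathfrak{so}_3\\
(13)&Sp_{2n}\times SL_{2k}&\mathfrak{sp}_{2k}\oplus\mathfrak{sp}_{2n-2k}&\mathfrak{sp}_{2k}\\
(15)&\mathrm{Spin}_n\times SL_k&\mathfrak{so}_k\oplus\mathfrak{so}_{n-k}&\mathfrak{so}_k\\
(20)&\mathrm{Spin}_{10}\times SL_2&\mathfrak g_2\oplus\mathfrak{sl}_2&\mathfrak{sl}_2\\
(21)&\mathrm{Spin}_{10}\times SL_3&\mathfrak{sl}_2\oplus\mathfrak{so}_3&\mathfrak{so}_3
\end{array}
\]
In type $(15)$ with $k=1$ the last factor is absent. A generic point is a tuple of linearly independent vectors, so $H$ maps injectively to the first factor. This factor is simple except for $\mathrm{Spin}_4$, and $\mathfrak{so}_k\oplus\mathfrak{so}_{4-k}$ lies in neither simple ideal of $\mathfrak{so}_4$. Thus (H3) holds.
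\end{proof}

The two forms in Corollary \ref{cor.explicit} can be treated directly.

\begin{lemma}\label{lem.examples}
The forms $\pm\Det$ and $\pm\Res$ satisfy {\rm (H)}. Moreover $C_{\Det}=\zeta(4)^{-1}$ and $C_{\Res}=\zeta(2)^{-1}$.
\end{lemma}

\begin{proof}
Condition (H) is unchanged when $P$ is multiplied by a non-zero constant. Let $G=SL_2^3$ act on $\CC^2\otimes\CC^2\otimes\CC^2$. A tensor with $\Det\ne0$ is equivalent to $c\,e_1^{\otimes3}+e_2^{\otimes3}$, where $\Det=c^2$, and its two summands are determined up to order. An element of $G$ which interchanges the two lines replaces $c$ by $-c$. So (H1) holds, and $H$ is the torus of triples $(\mathrm{diag}(t_i,t_i^{-1}))_i$ with $t_1t_2t_3=1$.

Next let $G=SL_2\times SL_2$ act on pairs of binary quadratic forms in $s,t$. A pencil without base point contains exactly two squares up to scalars. So a pair with $\Res\ne0$ is equivalent to $(cs^2,t^2)$, where $\Res=c^2$. Interchanging the squares again replaces $c$ by $-c$. So (H1) holds, and $H$ is the torus of pairs $(\mathrm{diag}(a,a^{-1}),\mathrm{diag}(a^{-2},a^2))$. In both cases (H2) and (H3) are now clear.

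Over $\FF_p$, for each $A\ne0$ there are $p^3$ matrices $B$ with $\Det(A,B)=0$. Indeed, if $A$ is invertible the condition is that $A^{-1}B$ is a scalar plus a nilpotent matrix, and if $A$ has rank one it is a non-trivial linear condition. Hence $1-\beta(p)=(1-p^{-1})(1-p^{-4})$ for $\Det$. The proportion of coprime pairs of binary quadratic forms over $\FF_p$ is $(1-p^{-1})(1-p^{-2})$.
\end{proof}

Thus both corollaries follow from Theorem \ref{th.main}. From now on, $P$ satisfies (H) and $G$ is defined over $\QQ$. By homogeneity, every $X_t$ with $t\ne0$ is geometrically a simply connected homogeneous space of $G$. We write $H_x$ for the stabilizer of $x$.

\section{Local densities}

Fix $x_0\in\ZZ^N$ with $m_0=P(x_0)\ne0$, and put $H=H_{x_0}$. Fix a finite Galois extension $E/\QQ$ which contains the group $\bmu_d$ of $d$-th roots of unity and splits $G$ and $H$. Let $p_0$ be a large constant, to be enlarged finitely many times. For $p>p_0$ we may assume that $p\nmid dm_0$, that $p$ is unramified in $E$, that $G$ and $H$ extend to reductive group schemes over $\ZZ_p$, and that $X_{m_0}=G/H$ over $\ZZ_p$. If $t\in\ZZ_p^\times$, then $X_t$ becomes isomorphic to $X_{m_0}$ over an unramified extension of $\ZZ_p$. By Lang's theorem and Hensel's lemma, $X_t(\ZZ_p)$ is a single orbit of $G(\ZZ_p)$, and
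\begin{equation}\label{eq.Lang}
\#X_t(\FF_p)=\#G(\FF_p)/\#H_x(\FF_p)\qquad(x\in X_t(\ZZ_p)).
\end{equation}

For a non-zero integer $m$, let $\rho_m$ be the representation of $\Gal(\overline\QQ/\QQ)$ on $\Pic(X_m\otimes\overline\QQ)\otimes\CC$. If $x$ is a point of $X_m$ over $\QQ$ or $\QQ_p$, then by \cite[Proposition 2.10]{CTX} the geometric Picard group of $X_m$ is isomorphic, as a Galois module, to the character group of $H_x$. In particular, $\rho_m=0$ if $H$ is semisimple.

\begin{lemma}\label{lem.Artin}
There are finitely many subfields $E_i$ of $E$, integers $n_i$, divisors $e_i>1$ of $d$ with $\bmu_{e_i}\subset E_i$, and one-dimensional characters $\chi_i$ of $\Gal(E/E_i)$, such that for all $m\ne0$
\[
\rho_m=\sum_i n_i\Ind_{E_i}^{\QQ}(\chi_i\psi_{i,m}).
\]
Here $\psi_{i,m}$ is the Kummer character of $(m/m_0)^{1/e_i}$ over $E_i$, composed with a fixed embedding of $\bmu_{e_i}$ in $\CC^\times$.
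\end{lemma}

\begin{proof}
Put $Y=X_{m_0}\otimes\overline\QQ$ and $V=\Pic(Y)\otimes\CC$. The group $\bmu_d$ acts on $Y$ by scalars, and $\Gal(\overline\QQ/E)$ acts trivially on $V$. So $V$ is a representation of $\bmu_d\rtimes\Gal(E/\QQ)$. Multiplication by $u=(m/m_0)^{1/d}$ identifies $Y$ with $X_m\otimes\overline\QQ$. Hence $\rho_m$ is the pullback of $V$ by $\sigma\mapsto(\sigma(u)/u,\sigma|_E)$.

If the class of a line bundle $L$ is fixed by $\bmu_d$, then $L^{\otimes d}$ is the pullback of the norm of $L$ to $Y/\bmu_d$. This quotient is the complement of a hypersurface in $\mathbf P^{N-1}$, whose Picard group is finite. Thus $V^{\bmu_d}=0$. Decompose $V$ into eigenspaces $V_\psi$ for the non-trivial characters $\psi$ of $\bmu_d$. If $\psi$ has order $e$, its stabilizer in $\Gal(E/\QQ)$ is $\Gal(E/\QQ(\bmu_e))$. So $V$ is a sum of representations induced from the representations $V_\psi$ of $\bmu_d\rtimes\Gal(E/\QQ(\bmu_e))$. We obtain the lemma by applying Brauer's induction theorem to $V_\psi$ as a representation of $\Gal(E/\QQ(\bmu_e))$.
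\end{proof}

For $p>p_0$, put $a_p(m)=\mathrm{tr}\,\rho_m(\Frob_p)$ if $p\nmid m$, and $a_p(m)=0$ if $p\mid m$. This is a bounded integer. For a prime $\mathfrak p$ of $E_i$ of norm $p$, the function $m\mapsto\psi_{i,m}(\mathfrak p)$ is a constant multiple of a character of $\FF_p^\times$ of order $e_i$. Hence $a_p(m)$ depends only on $m$ modulo $p$, and
\begin{equation}\label{eq.meanzero}
\sum_{m\bmod p}a_p(m)=0.
\end{equation}

\begin{definition}
For a non-zero $t\in\ZZ_p$, the local density is $\sigma_p(t)=\int_{X_t(\ZZ_p)}|\omega_t|_p$. We put
\[
h_p(v)=\max_{\ord_pt=v}\sigma_p(t),\qquad h(m)=\prod_{p\mid m}h_p(\ord_pm).
\]
\end{definition}

The image under $P$ of the Haar measure of $\ZZ_p^N$ is $\sigma_p(t)\,dt$. Let $S$ be a compact open subset of $\ZZ_p^N$ stable under $\ZZ_p^\times$. By homogeneity, the measure of $S\cap X_t$ depends only on the coset $t\,\ZZ_p^{\times d}$. If $\ord_pt=v$, this coset has volume at least $p^{-v}/(2d^2)$. Therefore
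\begin{equation}\label{eq.orbitvolume}
\int_{S\cap X_t}|\omega_t|_p\le2d^2p^v\vol\{x\in S\mid\ord_pP(x)=v\}.
\end{equation}
In particular, $\sigma_p$ is constant on the cosets of $\ZZ_p^{\times d}$.

\begin{lemma}\label{lem.density}
\begin{itemize}
\item[(1)] We have $\beta(p)=p^{-1}+O(p^{-3/2})$, and the set of $x\in\ZZ_p^N$ with $p^2\mid P(x)$ has volume $O(p^{-2})$.
\item[(2)] For $j=0,1,2$, we have $\sum_{v\ge j}h_p(v)p^{-v}\ll p^{-j}$.
\item[(3)] If $p>p_0$ and $p\nmid m$, then $\sigma_p(m)=1+a_p(m)p^{-1}+O(p^{-2})$.
\item[(4)] Let $p>p_0$ and $\ord_pm=1$. The points of $X_m(\ZZ_p)$ above a given smooth point of $D(\FF_p)$ have measure $p^{1-N}$, and those above the singular points have total measure $O(p^{-1})$. In particular, $\sigma_p(m)=1+O(p^{-1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $P$ is absolutely irreducible, the Lang--Weil estimate shows that $D(\FF_p)$ has $p^{N-1}+O(p^{N-3/2})$ points, of which $O(p^{N-2})$ are singular. With Hensel's lemma this gives (1). Assertion (2) follows from (1) and (\ref{eq.orbitvolume}) with $S=\ZZ_p^N$. For (4), we use Hensel's lemma at the smooth points, and apply (\ref{eq.orbitvolume}) to the set $S$ of points whose reduction is a singular point of $D$.

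In (3) we have $\sigma_p(m)=p^{1-N}\#X_m(\FF_p)$. For a connected reductive group $L$ over $\FF_p$ of bounded dimension, the order formula gives
\[
p^{-\dim L}\#L(\FF_p)=1-ap^{-1}+O(p^{-2}),
\]
where $a$ is the trace of Frobenius on the character group of $L$. Now (3) follows from (\ref{eq.Lang}).
\end{proof}

We enlarge $p_0$ so that $\sigma_p(m)\ge1/2$ whenever $p>p_0$ and $p^2\nmid m$.

\section{Mass formula for the level sets}

We first construct Brauer classes which serve for almost all level sets at once. For thin sets, see \cite[Chapters 9 and 13]{Se}, and for residues and purity, see \cite{CTS}.

\begin{proposition}\label{prop.Brauer}
There are a finite subset $B$ of $\Br(U)$ and a thin subset $\Theta$ of $\QQ$, containing $0$, with the following properties.
\begin{itemize}
\item[(1)] For an integer $m\notin\Theta$, all the characters $\chi_i\psi_{i,m}$ are non-trivial, and every non-zero element of $\Br(X_m)/\Br(\QQ)$ is the restriction of an element of $B$.
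\item[(2)] For $b\in B$, $p>p_0$ and $\ord_pm=1$, we have
\[
\int_{X_m(\ZZ_p)}{\bf e}(\inv_pb(x))\,|\omega_m|_p\ll p^{-1/2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $K=\QQ(t)$, and let $X_K$ be the generic fibre of $P:\Aff^N\to\Aff^1$. It is a homogeneous space of a simply connected semisimple group with connected reductive geometric stabilizers. For such a family, Colliot-Th\'el\`ene and Harari \cite[Th\'eor\`eme 2.6]{CTH} proved that the specialization map
\[
\Br(X_K)/\Br(K)\longrightarrow\Br(X_m)/\Br(\QQ)
\]
is an isomorphism of finite groups for all $m$ in a Hilbert subset of $\QQ$. Let $\Theta$ consist of $0$, the complement of this subset, and the $m$ such that $m/m_0$ is an $\ell$-th power in $E$ for some $\ell\mid d$. The last set is a finite union of cosets of the groups $\QQ^{\times\ell}$, so $\Theta$ is thin. For $m\notin\Theta$, the character $\chi_i\psi_{i,m}$ is non-trivial on $\Gal(\overline\QQ/E)$.

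Let $b\in\Br(X_K)$ represent a non-zero class modulo $\Br(K)$. As a class on $\Aff^N$, it can ramify only along finitely many fibres $X_\theta$, where $\theta$ is a closed point of $\Aff^1$. All these fibres are geometrically integral over $\QQ(\theta)$. For $\theta\ne0$, the residue of $b$ lies in $H^1_{\text{\'et}}(X_\theta,\QQ/\ZZ)$. This group equals $H^1(\QQ(\theta),\QQ/\ZZ)$, because $X_\theta$ is geometrically simply connected. By Faddeev's exact sequence, the residues of an element of $\Br(K)$ on $\Aff^1$ can be prescribed arbitrarily. After subtracting such an element, we have $b\in\Br(U)$ by purity. Let $B$ contain one such $b$ for each non-zero class. Then (1) holds.

Let $b\in B$, and let $\partial b\in H^1(\QQ(D),\QQ/\ZZ)$ be its residue along $D$. If $\partial b$ came from $H^1(\QQ,\QQ/\ZZ)$, then after one more subtraction $b$ would lie in $\Br(\Aff^N)=\Br(\QQ)$, which is impossible. So on some dense smooth open subset $D^\circ$ of $D$, the class $\partial b$ is given by a cyclic \'etale cover which is geometrically non-trivial. Spread out these data and enlarge $p_0$. If $x\in\ZZ_p^N$ satisfies $\ord_pP(x)=1$ and its reduction $\bar x$ lies in $D^\circ(\FF_p)$, then $x$ meets $D$ transversally. By \cite[Corollaire 2.4.3]{Ha}, we have
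\[
\inv_pb(x)=\partial b(\Frob_{\bar x})
\]
up to a fixed sign. Apply the Lang--Weil estimate to the twists of the cover. It shows that the values $\partial b(\Frob_{\bar x})$ are equidistributed in a coset of a non-trivial finite subgroup of $\QQ/\ZZ$, with an error $O(p^{N-3/2})$ in each count. Hence
\[
\sum_{\bar x\in D^\circ(\FF_p)}{\bf e}(\partial b(\Frob_{\bar x}))\ll p^{N-3/2}.
\]
Since $D\setminus D^\circ$ has $O(p^{N-2})$ points, (2) follows from Lemma \ref{lem.density} (4).
\end{proof}

For an integer $m\notin\Theta$, the representation $\rho_m$ has no invariant vector, so $L(1,\rho_m)$ is finite and positive. We define the singular series and its truncation by
\[
\fS(m)=L(1,\rho_m)\prod_p\frac{\sigma_p(m)}{L_p(1,\rho_m)},\qquad \fS_w(m)=\prod_{p\le w}\sigma_p(m).
\]
The first product converges absolutely by Lemma \ref{lem.density} (3). The second is defined for all $m\ne0$.

Fix a continuous function $\varphi\ge0$ with compact support in $U(\RR)$, and put
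\[
r_T(m)=\sum_{x\in\ZZ^N,\ P(x)=m}\varphi(x/T),\qquad J(t)=\int_{X_t(\RR)}\varphi\,|\omega_t|_\infty.
\]
Then $J$ is continuous with compact support in $\RR^\times$, and $\int J=\int\varphi$. Both $r_T(m)$ and $J(m/T^d)$ vanish unless $|m|\asymp T^d$, and from now on we consider only such $m$. Let $\Phi_T$ be the function on $\AAA^N$ which is the product of $\varphi(x_\infty/T)$ and the characteristic function of $\prod_p\ZZ_p^N$. We define
\[
\Mass_T(m)=\int_{G(\QQ)\backslash G(\AAA)}\ \sum_{x\in X_m(\QQ)}\Phi_T(g^{-1}x)\,dg.
\]
Here $dg$ is the Tamagawa measure, which has total volume $1$ by \cite{Kot}. The value of the integrand at $g=1$ is $r_T(m)$.

\begin{theorem}\label{th.mass}
For $m\notin\Theta$, we have
\[
\Mass_T(m)\le(1+\eta)\,T^{N-d}J(m/T^d)\,\fS(m)
\]
with $\eta=\#B$. If $\ord_pm=1$ for some $p>p_0$, the same holds with $\eta=O(p^{-1/2})$.
\end{theorem}

\begin{proof}
We follow \cite{BR} and \cite{WX}, and we may assume that $X_m(\QQ)\ne\emptyset$. Let $n$ be the order of $\Br(X_m)/\Br(\QQ)$, and give $X_m(\AAA)$ the measure
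\[
d\omega=L(1,\rho_m)\,|\omega_m|_\infty\prod_pL_p(1,\rho_m)^{-1}|\omega_m|_p.
\]
Let $x\in X_m(\QQ)$. The connected group $H_x$ has no non-trivial character over $\QQ$. On the open orbit $G(\AAA)x$, the measure $d\omega$ is the quotient of the Tamagawa measures of $G$ and $H_x$. By unfolding, the orbit $G(\QQ)x$ contributes
\[
\tau(H_x)\int_{G(\AAA)x}\Phi_T\,d\omega
\]
to the mass. By \cite[Th\'eor\`eme 10.1]{San} and \cite{Kot}, the Tamagawa number is
\[
\tau(H_x)=\#\Pic(H_x)/\#\ker^1(H_x),
\]
where $\ker^1(H_x)$ is the set of everywhere locally trivial classes in $H^1(\QQ,H_x)$. By \cite[Proposition 2.10]{CTX}, we have $\#\Pic(H_x)=n$. The $G(\QQ)$-orbits in $X_m(\QQ)\cap G(\AAA)x$ inject into $\ker^1(H_x)$. So if an adelic orbit contains $k$ rational orbits, each of them has $\tau(H_x)\le n/k$. Therefore
\[
\Mass_T(m)\le n\int_{G(\AAA)X_m(\QQ)}\Phi_T\,d\omega.
\]

Since $\Br(G_{\QQ_v})=\Br(\QQ_v)$ by \cite[Proposition 2.6]{CTX}, a Brauer class of $X_m$ is constant on each $G(\QQ_v)$-orbit. By the reciprocity law, $G(\AAA)X_m(\QQ)$ is orthogonal to $\Br(X_m)$. Orthogonality of characters now gives
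\[
\Mass_T(m)\le\sum_{b\in\Br(X_m)/\Br(\QQ)}\int_{X_m(\AAA)}\Phi_T(x)\prod_v{\bf e}(\inv_vb(x_v))\,d\omega.
\]
The term $b=0$ equals $T^{N-d}J(m/T^d)\fS(m)$. Every other term is a product of local integrals, each bounded in absolute value by the corresponding integral for $b=0$. This proves the first assertion. For the second, we use Proposition \ref{prop.Brauer} and $\sigma_p(m)\ge1/2$ at the place $p$.
\end{proof}

Let $K_p$ be the stabilizer of $\ZZ_p^N$ in $G(\QQ_p)$. It is a compact open subgroup.

\begin{corollary}\label{cor.pointwise}
For $m\notin\Theta$, we have $r_T(m)\ll T^{N-d}\fS(m)$.
\end{corollary}

\begin{proof}
Take a compact neighborhood $O$ of $1$ in $G(\RR)$, and a test function $\varphi'$ such that $\varphi'(g^{-1}u)\ge\varphi(u)$ for all $g\in O$ and $u\in\RR^N$. The integrand in the mass for $\varphi'$ is at least $r_T(m)$ on the image of $O\times\prod_pK_p$, which has a fixed positive measure. Now apply Theorem \ref{th.mass} to $\varphi'$.
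\end{proof}

\section{Analytic properties of the singular series}

The approximation of $L$-values by short Euler products in part (2) below is a standard consequence of zero density estimates (cf. \cite[\S2]{GS}).

\begin{proposition}\label{prop.series}
Let $m\notin\Theta$ and $|m|\asymp T^d$.
\begin{itemize}
\item[(1)] We have $\fS(m)\ll T^\varepsilon h(m)$ for every $\varepsilon>0$.
\item[(2)] There are a constant $A\ge3$ and a set $\cE_T$ of $O(T^{d-1/2})$ integers with the following property. Put $y=(\log T)^A$, and fix $w\ge p_0$. If $m\notin\cE_T$ and $p^2\nmid m$ for all $p>w$, then, uniformly in $m$,
\[
\fS(m)=\fS_w(m)\exp\Biggl(\sum_{w<p\le y}\frac{a_p(m)}p+O\Bigl(\frac1w+\sum_{p\mid m,\ p>w}p^{-1/2}\Bigr)+o(1)\Biggr).
\]
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{lem.Artin}, we have $L(s,\rho_m)=\prod_iL(s,\chi_i\psi_{i,m})^{n_i}$. Each $\chi=\chi_i\psi_{i,m}$ is a non-trivial Hecke character of bounded order of the fixed field $E_i$, and its conductor has norm $T^{O(1)}$. The standard upper bound and the Brauer--Siegel theorem give $T^{-\varepsilon}\ll|L(1,\chi)|\ll T^\varepsilon$. Together with Lemma \ref{lem.density} (2) and (3), this proves (1).

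We use the following zero density theorem for a fixed number field \cite{Hu}. There is a constant $c$ such that the $L$-functions of all primitive ray class characters with conductor of norm at most $Q$ have together
\[
O\bigl((QT)^{c(1-\sigma)}(\log QT)^c\bigr)
\]
zeros in the region $\mathrm{Re}\,s\ge\sigma$, $|\mathrm{Im}\,s|\le T$, for $1/2\le\sigma\le1$. Hence there is a constant $0<\alpha<1/4$ such that, apart from $O(T^{1/2})$ characters $\chi$ as above, $L(s,\chi)$ has no zero with $\mathrm{Re}\,s\ge1-\alpha$ and $|\mathrm{Im}\,s|\le T$. Let $\cE_T$ be the set of $m$ for which some $\chi_i\psi_{i,m}$ is one of the exceptions. The character $\psi_{i,m}$ confines $m$ to a bounded number of cosets of $\QQ^{\times e_i}$, and so to $O(T^{d/2})$ values. Since $d\ge2$, we have $\#\cE_T\ll T^{d-1/2}$.

For a non-exceptional $\chi$, the truncated explicit formula gives
\[
\sum_{N\mathfrak p\le v}\chi(\mathfrak p)\log N\mathfrak p\ll(v^{1-\alpha}+v/T)\log^2(vT)\qquad(v\ge2).
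\]
For $v\ge\exp(T^{1/4})$, the classical zero-free region gives the bound $v\exp(-c'\sqrt{\log v})$, as there is no exceptional real zero. Take $A=3/\alpha$. Partial summation then shows that $\sum_{N\mathfrak p>y}\chi(\mathfrak p)/N\mathfrak p=o(1)$. So for $m\notin\cE_T$ we have $L(1,\rho_m)=(1+o(1))\prod_{p\le y}L_p(1,\rho_m)$, and
\[
\fS(m)=(1+o(1))\,\fS_w(m)\prod_{w<p\le y}\sigma_p(m)\prod_{p>y}\frac{\sigma_p(m)}{L_p(1,\rho_m)}.
\]
Now (2) follows from Lemma \ref{lem.density} (3) and (4).
\end{proof}

\section{Sieve estimates}

We treat two cases together.
\begin{itemize}
\item[] \emph{Case} I. Let $\cR$ be the set of non-zero integers. Put $W=1$ and $\kappa=0$.
\item[] \emph{Case} II. Suppose that $\beta(p)<1$ for all $p$. Fix $0<\delta\le1/8$ and put $z=T^\delta$. Let $\cR$ be the set of integers with no prime factor less than $z$. Put
\[
W=\prod_{p<z}(1-\beta(p))\asymp\frac1{\delta\log T},\qquad\kappa=e^{-1/(4\delta)}.
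\]
\end{itemize}
Let $\mathbf E$ denote the mean over $\prod_p\ZZ_p^N$. In Case II, the fundamental lemma \cite[Lemma 6.3]{IK} provides weights $\xi_n^\pm$ with $|\xi_n^\pm|\le1$, supported on the square-free $n\le T^{1/4}$ composed of primes less than $z$, such that the functions $\nu^\pm(x)=\sum_{n\mid P(x)}\xi_n^\pm$ satisfy
\begin{equation}\label{eq.FL}
\nu^-(x)\le1_\cR(P(x))\le\nu^+(x),\qquad\mathbf E(\nu^\pm)=(1+O(\kappa))W.
\end{equation}
In Case I we put $\nu^\pm=1$. Then (\ref{eq.FL}) holds off $D$. Note that a level set of $P$ has $O(T^{N-1})$ integer points of size $O(T)$.

For a function $f$ on $\ZZ^N$ of period $q$, let $\mathbf E^*(f)$ be its mean over all $x$ modulo $q$ in Case I, and over the $x$ with $(P(x),q)=1$ in Case II. In both cases, the residues of $x$ modulo powers of distinct primes are independent under $\mathbf E^*$.

\begin{lemma}\label{lem.sieve}
Let $\cB$ be a box, and let $f$ have period $q\le T^{1/4}$. In Case {\rm II}, suppose that $f(x)=0$ when $(P(x),q)>1$. Then
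\[
\sum_{x\in\ZZ^N\cap T\cB}\nu^+(x)f(x)=O\bigl(T^NW\vol(\cB)\,|\mathbf E^*(f)|\bigr)+O_\cB\bigl(\|f\|_\infty T^{N-1/4}\bigr).
\]
\end{lemma}

\begin{proof}
Counting in residue classes modulo $nq$ and summing over $n\le T^{1/4}$, we get
\begin{equation}\label{eq.count}
\sum_{x\in\ZZ^N\cap T\cB}\nu^\pm(x)f(x)=T^N\vol(\cB)\,\mathbf E(\nu^\pm f)+O_\cB(\|f\|_\infty T^{N-1/4}).
\end{equation}
This settles Case I. In Case II, on the set where $(P(x),q)=1$, the function $\nu^+$ depends only on the components of $x$ at the primes not dividing $q$. Hence
\[
\mathbf E(\nu^+f)=\mathbf E^*(f)\,\mathbf E(\nu^+1_{(P,q)=1}).
\]
Since $\nu^+\ge0$, the last factor lies between $0$ and $\mathbf E(\nu^+)\ll W$.
\end{proof}

For $m\ne0$, we put
\[
M_{T,w}(m)=T^{N-d}J(m/T^d)\,\fS_w(m).
\]

\begin{lemma}\label{lem.total}
Both $\sum_{m\in\cR}r_T(m)$ and $\sum_{m\in\cR}M_{T,w}(m)$ are equal to
\[
T^NW\Bigl(\int\varphi+O(\kappa+w^{-1/2})+o(1)\Bigr).
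\]
\end{lemma}

\begin{proof}
For the first sum, approximate $\varphi$ by step functions, and use (\ref{eq.FL}) and (\ref{eq.count}) with $f=1$.

Consider the second sum in Case I, and split it according to the valuations $v_p=\ord_pm$ for $p\le w$. On each part, $\fS_w$ is periodic. So this part, divided by $T^N$, tends to
\[
\int\varphi\cdot\prod_{p\le w}\int_{\ord_pt=v_p}\sigma_p(t)\,dt.
\]
For all $T$ it is bounded by a constant times $\prod_{p\le w}h_p(v_p)p^{-v_p}$, which is summable over $(v_p)$ by Lemma \ref{lem.density} (2). As $\int_{\ZZ_p}\sigma_p=1$, the assertion follows by dominated convergence.

In Case II, only integers prime to all $p\le w$ occur once $T$ is large. On these, $\fS_w$ is periodic with a period composed of primes $p\le w$. Apply the fundamental lemma in each residue class, sifting by the primes $w<p<z$. Since $\int_{\ZZ_p^\times}\sigma_p=1-\beta(p)$, the sum is
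\[
T^N\prod_{p\le w}(1-\beta(p))\prod_{w<p<z}(1-p^{-1})\cdot\Bigl(\int\varphi+O(\kappa)+o(1)\Bigr).
\]
By Lemma \ref{lem.density} (1), the two products together equal $W(1+O(w^{-1/2}))$.
\end{proof}

\begin{definition}
Let $w\ge p_0$. An integer $m\in\cR$ with $|m|\asymp T^d$ is \emph{good} if
\begin{itemize}
\item[(a)] $m\notin\Theta$;
\item[(b)] $p^2\nmid m$ for all $p>w$;
\item[(c)] $m\notin\cE_T$, and $m$ has a prime factor greater than $w$;
\item[(d)] $\sum_{p\mid m,\ p>w}p^{-1/2}\le w^{-1/4}$;
\item[(e)] $\bigl|\sum_{w<p\le y}a_p(m)/p\bigr|\le w^{-1/4}$;
\item[(f)] $m\in m_0\ZZ_\ell^{\times d}$ for some prime $p_0<\ell\le w$ which splits completely in $E$.
\end{itemize}
\end{definition}

By Theorem \ref{th.mass} and Proposition \ref{prop.series} (2), we have, uniformly for good $m$,
\begin{equation}\label{eq.goodmass}
\Mass_T(m)\le\bigl(1+O(w^{-1/4})+o(1)\bigr)M_{T,w}(m).
\end{equation}

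\begin{proposition}\label{prop.bad}
We have
\[
\lim_{w\to\infty}\limsup_{T\to\infty}\frac1{T^NW}\sum_{m\in\cR\text{ not good}}r_T(m)=0.
\]
\end{proposition}

\begin{proof}
Let $\cB$ be a box containing the support of $\varphi$. For each of (a)--(f), we bound the contribution of the $m$ for which it is the first condition to fail.

(a) The generic fibre of $P$ is geometrically integral, so an irreducible cover of $\Aff^1$ pulls back to a generically irreducible cover of $\Aff^N$ of the same degree. Thus $P^{-1}(\Theta)$ is thin in $\QQ^N$. By Cohen's theorem \cite[\S13.1]{Se}, it has $O(T^{N-1/2}\log T)$ integer points in $T\cB$.

(b) For $p\le T^{1/8}$, Lemma \ref{lem.density} (1) shows that $O(T^Np^{-2})$ integer points of $T\cB$ satisfy $p^2\mid P(x)$. The sum over such $p>w$ is $O(T^N/w)$. In Case II only primes $p\ge z$ occur, and the sum is $O(T^{N-\delta})$. For larger $p$ we use the bound
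\begin{equation}\label{eq.crude}
r_T(m)\ll T^{N-d+\varepsilon}h(m)\qquad(m\notin\Theta),
\end{equation}
which follows from Corollary \ref{cor.pointwise} and Proposition \ref{prop.series} (1). For $0<Y\ll T^d$, Lemma \ref{lem.density} (2) gives
\[
\sum_{1\le n\le Y}h(n)\le Y\prod_{p\le Y}\Bigl(1+\sum_{v\ge1}h_p(v)p^{-v}\Bigr)\ll YT^\varepsilon.
\]
Writing $|m|=p^vn$ with $p\nmid n$, we see that the primes $p>T^{1/8}$ contribute
\[
\ll T^{N+2\varepsilon}\sum_{p>T^{1/8}}\sum_{v\ge2}h_p(v)p^{-v}\ll T^{N-1/8+2\varepsilon}.
\]

(c) Fix $k\ge1$, and first consider the $m$ divisible by $p^k$ for some $p\le w$. In Case II there are none for large $T$. In Case I their contribution, divided by $T^N$, has upper limit
\[
\ll\sum_{p\le w}\vol\{x\in\ZZ_p^N\mid\ord_pP(x)\ge k\},
\]
which tends to $0$ as $k\to\infty$. Every other $m$ has a prime factor greater than $w$ for large $T$, because $|m|\gg T^d$. By (b) and $h_p(1)\ll1$, it also satisfies $h(m)\ll_{k,w}T^\varepsilon$. So by (\ref{eq.crude}), those in $\cE_T$ contribute $O_{k,w}(T^{N-1/2+2\varepsilon})$. Letting $k\to\infty$, we find that the total is $o(T^NW)$.

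(d) The prime factors $p>y$ of $m$ add $O(y^{-1/2}\log T)=o(1)$ to the sum in (d). So in Case II, (d) holds for large $T$. In Case I,
\[
\sum_{x\in\ZZ^N\cap T\cB}\ \sum_{w<p\le y,\ p\mid P(x)}p^{-1/2}\ll T^N\sum_{p>w}p^{-3/2}\ll T^Nw^{-1/2}.
\]
Hence the contribution is $O(T^Nw^{-1/4})$.

(e) The function $f_p(x)=a_p(P(x))$ is bounded, has period $p$, and vanishes when $p\mid P(x)$. By (\ref{eq.meanzero}) and Lemma \ref{lem.density} (3),
\[
\mathbf E^*(f_p)\ll\frac1p\Bigl|\sum_{t=1}^{p-1}a_p(t)\sigma_p(t)\Bigr|\ll\frac1p.
\]
Thus $\mathbf E^*(f_pf_{p'})\ll(pp')^{-1}$ for $p\ne p'$. Expanding the square and applying Lemma \ref{lem.sieve} to each term, we obtain
\[
\sum_{x\in\ZZ^N\cap T\cB}\nu^+(x)\Bigl(\sum_{w<p\le y}\frac{f_p(x)}p\Bigr)^2\ll\frac{T^NW}w+y^2T^{N-1/4}.
\]
Hence the contribution is $(O(w^{-1/2})+o(1))T^NW$.

(f) For each $\ell>p_0$ which splits completely in $E$, the condition $P(x)\in m_0\ZZ_\ell^{\times d}$ depends only on $x$ modulo $\ell$. It holds on a subset of $\ZZ_\ell^N$ of volume
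\[
\sigma_\ell(m_0)(1-\ell^{-1})/d\ge1/(4d).
\]
Let $s(w)$ be the number of such primes $\ell\le w$. By Lemma \ref{lem.sieve}, the contribution is
\[
\bigl(O((1-1/(4d))^{s(w)})+o(1)\bigr)T^NW.
\]
Since $s(w)\to\infty$, the proof is complete.
\end{proof}

\section{Comparison of the number of points with the mass}

\begin{theorem}\label{th.ergodic}
Let $\ell>p_0$ split completely in $E$. For each $T$, let $\mathcal A_T$ be any subset of $\cR\cap m_0\ZZ_\ell^{\times d}$ disjoint from $\Theta$. Then
\[
\limsup_{T\to\infty}\frac1{T^NW}\sum_{m\in\mathcal A_T}\bigl(r_T(m)-\Mass_T(m)\bigr)\le0.
\]
\end{theorem}

We prepare for the proof. Put $\cG=G(\RR)\times G(\QQ_\ell)$, and let $\Gamma$ be the group of elements of $G(\QQ)$ lying in $K_p$ for all $p\ne\ell$. It preserves $\ZZ[1/\ell]^N$. Since $G$ is simply connected and splits over $\QQ_\ell$, the strong approximation theorem \cite[Theorem 7.12]{PR} shows that $G(\QQ)G(\QQ_\ell)$ is dense in $G(\AAA)$. Hence $\Gamma\,G(\QQ_\ell)$ is dense in $\cG$, and
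\begin{equation}\label{eq.SA}
\Gamma\backslash\cG=G(\QQ)\backslash G(\AAA)/\textstyle\prod_{p\ne\ell}K_p.
\end{equation}
We give this space its invariant probability measure. Let $Y$ be the compact open set of $v\in\ZZ_\ell^N$ with $P(v)\in m_0\ZZ_\ell^{\times d}$.

\begin{lemma}\label{lem.Mautner}
Let $v\in Y$. A bounded measurable function on $\Gamma\backslash\cG$ which is right invariant under $H_v(\QQ_\ell)$ is constant almost everywhere.
\end{lemma}

\begin{proof}
Since $G(\ZZ_\ell)$ is transitive on $X_{m_0}(\ZZ_\ell)$, the point $v$ is a scalar multiple of a point of $G(\ZZ_\ell)x_0$. So $H_v$ is conjugate to $H$, and it is a split reductive group over $\QQ_\ell$. The conjugates of a maximal torus are dense in $H_v$. By (H3), a split maximal torus therefore has non-trivial image in every simple factor of $G_{\QQ_\ell}$. Choose a cocharacter $c$ of this torus which is non-trivial in every factor.

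The function is invariant under $c(\ell)$. By Mautner's lemma, as an element of $L^2(\Gamma\backslash\cG)$ it is invariant under the unipotent radicals of the two opposite parabolic subgroups defined by $c$. These parabolic subgroups are proper in every factor, and $G$ is split and simply connected. So the two radicals generate $G(\QQ_\ell)$ (cf. \cite[\S\S I.1.5, I.2.3 and II.3]{Mar}). As $G(\QQ_\ell)$ is normal in $\cG$, the function is then left invariant under the dense subgroup $\Gamma\,G(\QQ_\ell)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.ergodic}]
The group $\cG$ acts on $Z=\RR^N\times\QQ_\ell^N$ and preserves the Haar measure $d\xi$. Let $\mu_T$ be the measure on $Z$ which gives weight $(T^NW)^{-1}$ to each point
\[
(x/T,\,x)\qquad\text{with }x\in\ZZ[1/\ell]^N\text{ and }P(x)\in\mathcal A_T.
\]
It is invariant under $\Gamma$.

Consider a set $S=\cB\times(a+\ell^k\ZZ_\ell^N)$, where $\cB$ is a box, $a\in\ell^{-j}\ZZ^N$ and $j,k\ge0$. If $x$ is counted by $\mu_T(S)$, then $x'=\ell^jx$ is an integer point of $\ell^jT\cB$ in a fixed residue class modulo $\ell^{j+k}$. In Case II, moreover, $P(x')=\ell^{jd}P(x)$ has no prime factor less than $z$ other than $\ell$. Use (\ref{eq.FL}) and (\ref{eq.count}), with $\ell$ omitted from the sifting primes. We obtain
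\[
\limsup_{T\to\infty}\mu_T(S)\le C\vol(\cB)\,\ell^{-kN}=C\vol(S),
\]
with a constant $C$ independent of $S$.

Choose a sequence $T\to\infty$ along which the upper limit in the theorem is attained. After passing to a subsequence, $\mu_T$ converges vaguely to a $\Gamma$-invariant measure bounded by $C\,d\xi$. We write it as $f(\xi)\,d\xi$ with a Borel function $0\le f\le C$. As $\Gamma$ is countable, we may assume that $f(\gamma\xi)=f(\xi)$ for all $\gamma\in\Gamma$ and all $\xi\in Z$.

Put $\Psi(u,v)=\varphi(u)1_Y(v)$, which is continuous with compact support on $Z$. For $g\in\cG$, put
\[
F_T(g)=\int_Z\Psi(g^{-1}\xi)\,d\mu_T(\xi).
\]
This is a non-negative function on $\Gamma\backslash\cG$. By (\ref{eq.SA}) and the inclusion $\mathcal A_T\subset m_0\ZZ_\ell^{\times d}$, we have
\begin{equation}\label{eq.FT}
F_T(1)=\frac1{T^NW}\sum_{m\in\mathcal A_T}r_T(m),\qquad\int_{\Gamma\backslash\cG}F_T=\frac1{T^NW}\sum_{m\in\mathcal A_T}\Mass_T(m).
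\end{equation}
Along our sequence, $F_T$ converges pointwise to the continuous function
\[
F(g)=\int_Z\Psi(g^{-1}\xi)f(\xi)\,d\xi=\int_Z\Psi(\xi)f(g\xi)\,d\xi.
\]
Fix $\xi=(u,v)$ with $v\in Y$. The function $g\mapsto f(g\xi)$ is left invariant under $\Gamma$ and right invariant under $H_v(\QQ_\ell)$. By Lemma \ref{lem.Mautner}, it is constant almost everywhere. By Fubini's theorem, $F$ is orthogonal to every compactly supported continuous function on $\cG$ of integral zero. So $F$ is constant, and Fatou's lemma gives
\[
\lim F_T(1)=F(1)=\int_{\Gamma\backslash\cG}F\le\liminf\int_{\Gamma\backslash\cG}F_T.
\]
In view of (\ref{eq.FT}), this is the required inequality.
\end{proof}

\section{Asymptotic formula for the number of prime values}

\begin{theorem}\label{th.HL}
Suppose that $P$ satisfies {\rm (H)}. Then
\begin{align}
&\lim_{w\to\infty}\limsup_{T\to\infty}\frac1{T^N}\sum_{m\ne0}\bigl|r_T(m)-M_{T,w}(m)\bigr|=0,\label{eq.HL1}\\
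&\lim_{w\to\infty}\limsup_{T\to\infty}\frac{\log T}{T^N}\sum_{m\text{ prime}}\bigl|r_T(m)-M_{T,w}(m)\bigr|=0.\label{eq.HL2}
\end{align}
\end{theorem}

\begin{proof}
We work in either case of Section 6, and write $a^+=\max(a,0)$. For each of the finitely many primes $\ell$ allowed in condition (f), apply Theorem \ref{th.ergodic} to the set of good $m\in m_0\ZZ_\ell^{\times d}$ with $r_T(m)>\Mass_T(m)$. This gives
\[
\sum_{m\text{ good}}\bigl(r_T(m)-\Mass_T(m)\bigr)^+=o(T^NW).
\]
Combining this with (\ref{eq.goodmass}), Lemma \ref{lem.total} and Proposition \ref{prop.bad}, we get
\[
\lim_{w\to\infty}\limsup_{T\to\infty}\frac1{T^NW}\sum_{m\in\cR}\bigl(r_T(m)-M_{T,w}(m)\bigr)^+=0.
\]
On the other hand, by Lemma \ref{lem.total},
\[
\sum_{m\in\cR}\bigl(r_T(m)-M_{T,w}(m)\bigr)=\bigl(O(\kappa+w^{-1/2})+o(1)\bigr)T^NW.
\]
Since $|a|=2a^+-a$, it follows that
\begin{equation}\label{eq.L1}
\limsup_{w\to\infty}\limsup_{T\to\infty}\frac1{T^NW}\sum_{m\in\cR}\bigl|r_T(m)-M_{T,w}(m)\bigr|\ll\kappa.
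\end{equation}
In Case I this is (\ref{eq.HL1}).

If $\beta(p)=1$ for some $p$, then $r_T(m)$ and $M_{T,w}(m)$ vanish for all primes $m\ne p$ once $w\ge p$, and (\ref{eq.HL2}) is trivial. Otherwise we use Case II. All primes $m\asymp T^d$ belong to $\cR$, and $W\ll(\delta\log T)^{-1}$. So by (\ref{eq.L1}), the double upper limit in (\ref{eq.HL2}) is $O(\delta^{-1}e^{-1/(4\delta)})$, with an implied constant independent of $\delta$. This upper limit does not depend on $\delta$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
We first prove (\ref{eq.BH}). On the integers prime to all $p\le w$, the function $\fS_w$ is periodic, with mean $\prod_{p\le w}(1-\beta(p))/(1-p^{-1})$. By the prime number theorem for arithmetic progressions,
\[
\sum_{m\text{ prime}}M_{T,w}(m)=\Biggl(\prod_{p\le w}\frac{1-\beta(p)}{1-p^{-1}}\int_0^\infty J(t)\,dt+o(1)\Biggr)\frac{T^N}{d\log T}.
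\]
Letting $w\to\infty$ and using (\ref{eq.HL2}), we obtain
\begin{equation}\label{eq.smooth}
\sum_{x\in\ZZ^N,\ P(x)\text{ prime}}\varphi(x/T)=\Bigl(C_P\int_{P>0}\varphi+o(1)\Bigr)\frac{T^N}{d\log T}.
\end{equation}

Let $\varepsilon>0$. The boundary of $\Omega$ and $\overline\Omega\cap D(\RR)$ are compact sets of measure zero. So we can choose $\varphi$ with $0\le\varphi\le1_\Omega$ such that $\varphi=1_\Omega$ outside finitely many boxes of total volume less than $\varepsilon$. If $\beta(p)=1$ for some $p$, the left side of (\ref{eq.BH}) is $O(T^{N-1})$ and $C_P=0$, so there is nothing to prove. Otherwise, apply Lemma \ref{lem.sieve} in Case II with $\delta=1/8$ and $f=1$. The dilates of these boxes contain $(O(\varepsilon)+o(1))T^N/\log T$ integer points at which $P$ is a prime not less than $z$. They contain $O_\varepsilon(zT^{N-1})$ integer points at which $P$ is a smaller prime. Hence (\ref{eq.BH}) follows from (\ref{eq.smooth}) on letting $\varepsilon\to0$.

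To prove (\ref{eq.Chowla}), split the sum $\sum_{m\ne0}\lambda(m)M_{T,w}(m)$ according to the valuations of $m$ at the primes $p\le w$, as in the proof of Lemma \ref{lem.total}. On each part $\fS_w$ is periodic, and $\lambda$ has mean zero in every arithmetic progression. By the same dominated convergence argument, the sum is $o(T^N)$. Then (\ref{eq.HL1}) gives
\[
\sum_{x\in\ZZ^N}\lambda(P(x))\,\varphi(x/T)=o(T^N).
\]
With $\varphi$ as above, replacing $\varphi$ by $1_\Omega$ changes this sum by at most $(\varepsilon+o(1))T^N$. Letting $\varepsilon\to0$, we obtain (\ref{eq.Chowla}).
\end{proof}

\end{document}
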